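\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[text={158mm,235mm},centering]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{quest}{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\CO}{\mathcal{O}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\db}{\bar{\partial}}
\newcommand{\Dm}{D_{\min}}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\ad}{ad}
\numberwithin{equation}{section}

\begin{document}

\title{Rational curves and the locus of minimal rank of a holomorphic Poisson structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every point of a compact K\"ahler Poisson manifold is joined to the locus of minimal rank by a chain of rational curves lying in the Zariski closure of its symplectic leaf. As applications, we show that this locus dominates the rational quotient, detects all holomorphic forms and, in the projective case, supports the Chow group of zero-cycles. This extends Howard's theorem on zeros of vector fields to arbitrary Poisson structures. The proof rests on a fixed point theorem of Borel type for Poisson fibrations.
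\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A holomorphic vector field with non-empty zero set $Z$ places strong restrictions on a compact K\"ahler manifold $X$. Howard \cite{How72} proved, for projective $X$, that there are no holomorphic $p$-forms with $p>\dim Z$. Carrell and Lieberman \cite{CL73} then showed that $h^{p,q}(X)=0$ whenever $|p-q|>\dim Z$. Behind the first statement lies a geometric fact: the flow is contained in a linear algebraic group, whose orbit closures lead every point to $Z$ along rational curves; see \cite{Som73,Lie78}. The purpose of this paper is to establish the corresponding picture for holomorphic Poisson structures.

Let $(X,\pi)$ be a connected compact K\"ahler manifold with a holomorphic Poisson bi-vector field. Its \emph{degeneracy loci} are the analytic sets
$$
D_{2k}=\{x\in X\mid \operatorname{rank}\pi(x)\leq 2k\}.
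$$
We write $\Dm$ for the smallest non-empty one, so $\Dm$ is the zero set of $\pi$ when $\pi$ has a zero. Bondal \cite{Bon93} conjectured that $\dim D_{2k}\geq 2k+1$ for $2k<\dim X$ if $X$ is Fano, and Beauville \cite{Bea11} proposed a version without the Fano hypothesis. Bondal's conjecture holds in dimension at most five by work of Polishchuk \cite{Pol97}, Gualtieri--Pym \cite{GP13} and Druel--Pereira--Pym--Touzet \cite{DPPT26}. The papers \cite{DPPT22,DPPT26} also relate compact leaves, and leaves with small boundary, to holomorphic forms on $X$. On the homological side, Chen--Chen--Yang--Yang \cite{CCYY25} computed the contribution of a Poisson submanifold to the Koszul--Brylinski homology of a Poisson blow-up, by way of Poisson projective bundles. These results suggest the following problem.

\begin{quest}
How much of the geometry of $X$ is carried by the locus where $\pi$ is most degenerate?
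\end{quest}

There is no group action to work with, the symplectic leaves are usually transcendental, and their closures are usually singular. Nevertheless, the rational curves exist. We say that a point is \emph{joined to $Z$ by a rational chain in $Y$} if it belongs to $Z$, or lies on a connected compact curve in $Y$ which meets $Z$ and has rational components.

\begin{thm}\label{main}
Let $(X,\pi)$ be a connected compact K\"ahler Poisson manifold. Then every point $x\in X$ is joined to $\Dm$ by a rational chain in the Zariski closure of the symplectic leaf through $x$.
\end{thm}

No positivity is assumed, and there is no condition on the leaves or on the singularities of $\pi$. The main step is a relative fixed point theorem.

\begin{thm}\label{relative}
Let $f:(M,\pi_M)\to(T,\pi_T)$ be a proper Poisson submersion between connected holomorphic Poisson manifolds, with $M$ K\"ahler. Suppose that the fibers $M_t$ are connected and satisfy $H^i(M_t,\CO_{M_t})=0$ for all $i>0$. If $\pi_T$ has rank at most $2j$ everywhere, then every fiber contains a point at which $\pi_M$ has rank at most $2j$.
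\end{thm}

The proofs also give the following answer to the Question.

\begin{cor}\label{howard}
Let $(X,\pi)$ be as in Theorem \ref{main}.
\begin{itemize}
\item[(i)] Some irreducible component $W$ of $\Dm$ meets the general fiber of the rational quotient $X\dashrightarrow R$. In particular $\dim\Dm\geq\dim R$.
\item[(ii)] The restriction $H^0(X,\Omega^p_X)\to H^0(W_{\rm reg},\Omega^p_{W_{\rm reg}})$ is injective for all $p$. In particular,
$$
h^{p,0}(X)=0\quad\text{for } p>\dim\Dm .
$$
\item[(iii)] If $X$ is projective, then $\mathrm{CH}_0(Y\cap\Dm)\to\mathrm{CH}_0(Y)$ is surjective for $Y=X$ and for every Poisson subvariety $Y\subset X$.
\end{itemize}
\end{cor}

Part (ii) contains Howard's theorem. The examples in \S\,\ref{examples} show that the bound is attained, that the chains cannot in general be tangent to the leaves, that the K\"ahler hypothesis is needed, and that the Carrell--Lieberman bound on $|p-q|$ fails for Poisson structures. We do not settle Bondal's conjecture: for a Fano manifold $R$ is a point, and (i) gives no positive lower bound.

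Three auxiliary arguments adapt earlier ideas. Lemma \ref{contraction} is a variant of the use of Hodge symmetry in \cite{LPT18,DPPT22}. Proposition \ref{regular} carries the Monge--Amp\`ere and volume comparison method of Demailly--Peternell--Schneider \cite{DPS93} over to a leaf. Proposition \ref{base-rank} adapts Demailly's integrability argument \cite{Dem02}, applied to foliations with trivial canonical class in \cite{LPT18}, to singular Poisson subvarieties. Directed positive currents are used for a related purpose in \cite{DPPT26}.

The plan is the following. Section \ref{prelim} collects facts on Poisson subvarieties, rational quotients and contraction operators. Section \ref{sec-regular} treats regular foliations with trivial determinant. Theorem \ref{relative} is proved in \S\,\ref{sec-relative}, and Theorem \ref{main} and Corollary \ref{howard} in \S\,\ref{sec-quotient}. Examples are given in \S\,\ref{examples}. Appendix \ref{appendix} constructs the cut-off functions needed in \S\,\ref{sec-quotient}.

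\section{Preliminaries}\label{prelim}

Throughout, $(X,\pi)$ is a connected compact K\"ahler Poisson manifold of dimension $n$ with K\"ahler form $\omega$. Subvarieties are reduced closed analytic subsets, and the Zariski topology is the analytic one.

\subsection{Poisson subvarieties}

A subvariety $Y$ of a holomorphic Poisson manifold is a \emph{Poisson subvariety} if $\{\mathcal I_Y,\CO\}\subset\mathcal I_Y$. Equivalently, $Y$ is preserved by the flows of all local Hamiltonian vector fields. It follows that the irreducible components of $Y$, the singular locus $\Sing Y$ and the sets $Y\cap D_{2k}$ are again Poisson subvarieties; see \cite{Pol97}. The bi-vector field is tangent to $Y_{\rm reg}$ and induces there a Poisson structure of the same rank.

\begin{lem}\label{closure}
The Zariski closure $Y$ of a symplectic leaf of $X$ is a Poisson subvariety.
\end{lem}

\begin{proof}
The points of $Y$ at which $\pi^\sharp(dg)$ vanishes for all local sections $g$ of $\mathcal I_Y$ form a closed analytic set. This set contains the leaf, because $dg$ annihilates the image of $\pi^\sharp$ along the leaf. Hence it is all of $Y$.
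\end{proof}

\subsection{Rational quotients}

We use the following results of Campana \cite{Cam92,Cam04}, Koll\'ar--Miyaoka--Mori \cite{KMM92}, Graber--Harris--Starr \cite{GHS03} and Ou \cite[Theorem 1.1]{Ou25}. In the projective case Ou's theorem is due to \cite{BDPP13}.

\begin{thm}\label{mrc}
Let $Y$ be a connected compact K\"ahler manifold. There is a dominant meromorphic map $f:Y\dashrightarrow R$ to a compact K\"ahler manifold, the rational quotient, such that:
\begin{itemize}
\item[(i)] $f$ restricts to a proper submersion $Y^0\to R^0$ between dense Zariski open sets, with rationally connected fibers;
\item[(ii)] $R$ is not uniruled, and hence $K_R$ is pseudo-effective.
\end{itemize}
\end{thm}

The fibers in (i) satisfy $H^i(\CO)=0$ for $i>0$, and any two points of such a fiber are joined by a rational chain in it.

\begin{lem}\label{specialize}
Let $Z\subset Y\subset X$ be subvarieties, with $Y$ irreducible. If all points of a non-empty open subset of $Y$ are joined to $Z$ by rational chains in $Y$, then so are all points of $Y$.
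\end{lem}

\begin{proof}
Connected curves with rational components and area at most $N$ form a compact analytic subset of the cycle space of $X$; see \cite{Fuj78,Lie78,Cam04}. By the proper mapping theorem, those contained in $Y$ and meeting $Z$ sweep out an analytic set $E_N\subset Y$. By Baire's theorem some $Z\cup E_N$ has an interior point in $Y$, and therefore equals $Y$.
\end{proof}

\subsection{Contraction on Dolbeault cohomology}

Contraction $\iota_v$ with a holomorphic multi-vector field of even degree commutes with $\db$. It therefore acts on Dolbeault cohomology.

\begin{defn}
Let $\tau$ be the largest integer $j\geq0$ such that $\iota_{\pi^j}\eta\neq0$ for some $\eta\in H^0(X,\Omega_X^{2j})$.
\end{defn}

The function $\iota_{\pi^j}\eta$ is constant, so
\begin{equation}\label{lower}
\operatorname{rank}\pi(x)\geq2\tau\quad\text{for all }x\in X.
\end{equation}

\begin{lem}\label{contraction}
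If $j>\tau$, then $\iota_{\pi^j}$ acts as zero on $H^{\bullet,\bullet}_{\db}(X)$.
\end{lem}

\begin{proof}
Put $m=2j$ and $v=\pi^j$. We may assume $m\leq n$. Let $L=\omega\wedge(-)$. For a $(1,0)$-vector $w$, the commutator $[L,\iota_w]$ is multiplication by the $(0,1)$-form $-\iota_w\omega$, and it commutes with $L$. Hence $(\ad L)^m\iota_v$ is multiplication by a $(0,m)$-form. Evaluating on $1$ shows that this form is $\iota_v\omega^m$.

The Lefschetz triple makes $\operatorname{End}H^{\bullet,\bullet}_{\db}(X)$ a finite-dimensional $\mathfrak{sl}_2$-module, in which $\iota_v$ has weight $-m$. Since $(\ad L)^m$ is injective in weight $-m$, it suffices to prove $[\iota_v\omega^m]=0$. By Hodge symmetry, $[\iota_v\omega^m]=[\bar\eta]$ for a holomorphic $m$-form $\eta$. A computation in a unitary frame gives a constant $c$ with
$$
\int_X\eta\wedge\bar\eta\wedge\omega^{n-m}
=\int_X\eta\wedge\iota_v\omega^m\wedge\omega^{n-m}
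=c\int_X(\iota_v\eta)\,\omega^n .
$$
The right-hand side vanishes because $j>\tau$. Thus $\eta=0$.
\end{proof}

\section{Regular foliations with trivial determinant}\label{sec-regular}

The purpose of this section is to prove the following non-vanishing statement.

\begin{prop}\label{regular}
Let $(Z,\omega)$ be a compact K\"ahler manifold and $\mathcal F\subset\CT_Z$ an involutive holomorphic subbundle of rank $p\geq1$. If $v$ is a nowhere vanishing holomorphic section of $\wedge^p\mathcal F$, then the $(0,p)$-form $\iota_v\omega^p$ is not $\db$-exact.
\end{prop}

A complete K\"ahler manifold has \emph{bounded geometry} if each point is the center of a holomorphic coordinate ball of a fixed radius, in which the metric is uniformly equivalent to the Euclidean one and has uniformly bounded derivatives of each order.

\begin{thm}[{Cheng--Yau \cite[\S\,4]{CY80}}]\label{cy}
Let $(\Sigma,\omega)$ be a complete K\"ahler manifold of dimension $p$ with bounded geometry. Let $g$ be a real function which is bounded together with its derivatives of each order. For every $\varepsilon>0$ there is a smooth function $u$, with $u$ and $du$ bounded, such that $\omega+i\partial\db u$ is a K\"ahler form uniformly equivalent to $\omega$ and
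$$
(\omega+i\partial\db u)^p=e^{\varepsilon u-g}\omega^p .
$$
\end{thm}

\begin{proof}[Proof of Proposition \ref{regular}]
Let $\Sigma$ be a leaf of $\mathcal F$, with the metric induced by $\omega$. A finite cover of $Z$ by foliation charts shows that $\Sigma$ is complete with bounded geometry. Let $\Omega$ be the holomorphic volume form on $\Sigma$ dual to $v$. Then $\omega^p=e^{g}\,i^{p^2}\Omega\wedge\bar\Omega$ on $\Sigma$, where $g$ is the restriction of a smooth function on $Z$.

Suppose that $\iota_v\omega^p=\db\gamma$ on $Z$. On $\Sigma$ we have $\omega^p=\pm\Omega\wedge\iota_v\omega^p$, so
\begin{equation}\label{bounded-primitive}
\omega^p=d\beta,\qquad \beta=\pm\Omega\wedge\gamma,
\end{equation}
and $\beta$ is bounded. We contradict this by constructing an integrable weight with small logarithmic derivative.

Fix $\varepsilon>0$ and take $u$ from Theorem \ref{cy}. Put $\omega_\varepsilon=\omega+i\partial\db u$ and $w=\varepsilon u$. Since $\omega_\varepsilon^p=e^w i^{p^2}\Omega\wedge\bar\Omega$, we have
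$$
\operatorname{Ric}(\omega_\varepsilon)=-i\partial\db w=\varepsilon\omega-\varepsilon\omega_\varepsilon\geq-\varepsilon\omega_\varepsilon .
$$
By Bishop's theorem, $\omega_\varepsilon$-balls of radius $r$ have volume $O(e^{a\sqrt\varepsilon r})$, where $a>0$ depends only on $p$. Let $\delta$ be $2a\sqrt\varepsilon$ times the $\omega_\varepsilon$-distance from a fixed point. Then $e^{-\delta}$ is integrable, and almost everywhere
\begin{equation}\label{gradient}
i\partial\delta\wedge\db\delta\leq A\varepsilon\omega_\varepsilon=A(\varepsilon\omega+i\partial\db w),
\end{equation}
with $A>0$ depending only on $p$. For real Lipschitz functions $\varphi$, set
$$
\chi=e^{-\delta+Aw},\qquad V=\int_\Sigma\chi\,\omega^p,\qquad
\|\varphi\|^2=\int_\Sigma\chi\, i\partial\varphi\wedge\db\varphi\wedge\omega^{p-1}.
$$
For fixed $\varepsilon$ the two metrics are equivalent, and $w$, $dw$, $i\partial\db w$ and $d\delta$ are bounded. Thus $0<V<\infty$, all integrals below converge, and completeness justifies integration by parts.

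Multiply \eqref{gradient} by $\chi\,\omega^{p-1}$ and integrate. Using $\partial\chi=\chi(-\partial\delta+A\partial w)$, we get
$$
\|\delta\|^2\leq A\varepsilon V+A\|\delta\|\,\|w\|-A^2\|w\|^2 .
$$
Since $(x+y)^2\leq4(x^2-xy+y^2)$, this gives
$$
\|\log\chi\|^2\leq(\|\delta\|+A\|w\|)^2\leq4A\varepsilon V .
$$
Now \eqref{bounded-primitive} and the Cauchy--Schwarz inequality yield
$$
V=-\int_\Sigma d\chi\wedge\beta\leq C\,V^{1/2}\|\log\chi\|\leq2C\sqrt{A\varepsilon}\,V,
$$
where $C$ depends only on $p$ and $\sup|\beta|_\omega$. This is impossible for small $\varepsilon$.
\end{proof}

\section{Comparison of ranks under Poisson fibrations}\label{sec-relative}

In this section we prove Theorem \ref{relative}. We first reduce to a base with zero bracket and pass to a smallest Poisson subvariety dominating the base. We then show that its leaves are vertical, and apply Proposition \ref{regular} to a fiber.

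\subsection{Reduction to a minimal subvariety}\label{reduction}

Let $2j$ be the maximal rank of $\pi_T$. The image under $f$ of the locus where $\pi_M$ has rank at most $2j$ is closed and analytic. So it suffices to treat fibers over points where $\pi_T$ has rank $2j$.

Near such a point, choose coordinates $(x,y,t)$ with $\pi_T=\sum_{i=1}^j\partial_{x_i}\wedge\partial_{y_i}$. The pullbacks of the $x_i$ and $y_i$ satisfy the canonical commutation relations on $M$. Hence the submanifold $\{x=y=0\}\subset M$ carries the Dirac bracket, whose rank at each point is $\operatorname{rank}\pi_M-2j$. The functions $t_a$ commute for this bracket.

We may therefore assume that $T$ is a ball and $\pi_T=0$. We must show that $\pi_M$ has a zero on each fiber. By analyticity, it is enough to do so over some non-empty open subset. From now on, to \emph{shrink} a ball means to replace it by a ball contained in it, not necessarily concentric.

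The hypothesis gives $R^if_*\CO_M=0$ for $i>0$, so $H^1(M,\CO_M)=H^2(M,\CO_M)=0$. The fibers are projective by Kodaira's theorem, and $M$ is diffeomorphic to $M_t\times T$. By the exponential sequence, an ample class on a fiber is the restriction of the class of a line bundle $\mathcal L$ on $M$. After shrinking $T$, this bundle is relatively ample.

Consider all pairs $(B,Y)$, where $B\subset T$ is a ball and $Y\subset f^{-1}(B)$ is an irreducible Poisson subvariety with $f(Y)=B$. Choose one with $\dim Y$ minimal. Neither $\Sing Y$ nor the locus in $Y$ where the rank drops can dominate $B$. After shrinking $B$ and passing to a connected component, we may assume:
\begin{itemize}
\item[(a)] $Y\to B$ is a proper submersion of manifolds with connected fibers, and $\pi_M$ has constant rank $2r$ along $Y$;
\item[(b)] over no ball $B'\subset B$ does $Y\cap f^{-1}(B')$ contain a proper Poisson subvariety mapping onto $B'$.
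\end{itemize}
Both properties persist when $B$ is shrunk.

\subsection{Hamiltonian vector fields from the base}

The next lemma plays the role of Borel's fixed point theorem. The zero set of a Hamiltonian vector field need not be a Poisson subvariety, so we use the center of a valuation instead.

\begin{lem}\label{borel}
For every $g\in\CO(B)$, the vector field $\xi=\{g,-\}$ vanishes on $Y$.
\end{lem}

\begin{proof}
Suppose that $\xi|_Y\neq0$.

\emph{Step 1. A Poisson field.} The field $\xi$ is vertical because $\pi_T=0$. If $g_{\alpha\beta}$ are transition functions of $\mathcal L$, then the cocycle $\xi(g_{\alpha\beta})/g_{\alpha\beta}$ is a coboundary, since $H^1(f^{-1}(B),\CO)=0$. Hence there is an operator $\nabla$ on $\mathcal L$ with $\nabla(as)=\xi(a)s+a\nabla s$. It is $\CO_B$-linear, and it acts on all powers of $\mathcal L|_Y$ because $\xi$ is tangent to $Y$.

Replace $\mathcal L$ by a power and shrink $B$. By relative Serre vanishing, we may assume that a basis $s_0,\dots,s_N$ of $f_*(\mathcal L|_Y)$ embeds $Y$ in $B\times\PP^N$, with image defined by finitely many homogeneous polynomials over $\CO(B)$. We may also assume that each section of $\mathcal L^k|_Y$, for $1\le k\leq4$, is a form of degree $k$ in the $s_i$ over $\CO(B)$. After shrinking again, the eigenvalues of $\nabla$ are holomorphic functions on $B$. We can then take each $s_i$ to be a generalized eigenvector, with eigenvalue $\lambda_i$, and $s_0$ to be an eigenvector.

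Let $K$ be the fraction field of $\CO(B)$, and let $E=K(s_1/s_0,\dots,s_N/s_0)$, a field of meromorphic functions on $Y$. If $s$ is one of the $s_i$, then $s^4\{s_k/s,s_l/s\}$ and $s^2\{t_a,s_k/s\}$ are holomorphic sections of $\mathcal L^4|_Y$ and $\mathcal L^2|_Y$. Therefore
$$
C_s=K[s_0/s,\dots,s_N/s]
$$
is closed under the bracket, and so is its fraction field $E$. We have $\{K,K\}=0$, and $\xi$ is a non-zero $K$-linear derivation of $E$ which is also a derivation of the bracket.

\emph{Step 2. A grading.} For $\lambda\in K$, let $E_\lambda\subset E$ be the set of elements killed by a power of $\xi-\lambda$. Then $\mathcal A=\bigoplus_\lambda E_\lambda$ is a graded domain. Its fraction field is $E$, since $s_i/s_0\in E_{\lambda_i-\lambda_0}$. We claim that
\begin{equation}\label{graded}
\{E_\lambda,E_\mu\}\subset E_{\lambda+\mu}.
\end{equation}
Indeed, for $a\in E_\lambda$ and $b\in E_\mu$,
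$$
(\xi-\lambda-\mu)\{a,b\}=\{(\xi-\lambda)a,b\}+\{a,(\xi-\mu)b\}+a\{\lambda,b\}+b\{a,\mu\}.
$$
The operators $\{\lambda,-\}$ and $\{\mu,-\}$ are $K$-linear, and they commute with $\xi$ by the Jacobi identity. So the last two terms lie in $E_{\lambda+\mu}$. The first two do so by induction on the sum of the nilpotency orders of $a$ and $b$. This proves \eqref{graded}.

\emph{Step 3. A valuation.} We construct a non-trivial real valuation $v$ on $E$, trivial on $K$, such that
\begin{equation}\label{poisson-val}
v(\{a,b\})\geq v(a)+v(b).
\end{equation}
If $E_{\lambda'}\neq0$ for some $\lambda'\neq0$, choose a $\mathbb Q$-linear map $\ell:K\to\mathbb R$ with $\ell(\lambda')\neq0$. For $0\neq a=\sum a_\lambda\in\mathcal A$ put
$$
v(a)=\min\{\ell(\lambda)\mid a_\lambda\neq0\}.
$$
Otherwise $\xi$ is locally nilpotent and non-zero on $\mathcal A=E_0$, and we put
$$
v(a)=-\max\{k\mid\xi^ka\neq0\}.
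$$
In both cases $v$ is a non-trivial valuation on the domain $\mathcal A$, trivial on $K$. It satisfies \eqref{poisson-val}, by \eqref{graded} in the first case and by the Leibniz rule in the second. The quotient rule extends the inequality to $E$.

\emph{Step 4. The center.} Choose $s=s_i$ with $v(s_i/s_0)$ minimal, so that $v\geq0$ on $C_s$. Then $\mathfrak p=\{a\in C_s\mid v(a)>0\}$ is a prime ideal. It is non-zero because $v$ is non-trivial, and $\{\mathfrak p,C_s\}\subset\mathfrak p$ by \eqref{poisson-val}.

Let $b_1,\dots,b_l$ generate $\mathfrak p$. The bracket of each $b_k$ with each coordinate $t_a$ or $s_c/s$ is a $C_s$-linear combination of $b_1,\dots,b_l$. Shrink $B$ so that the finitely many elements of $K$ occurring in these expressions are holomorphic. Then
$$
Z=\{b_1=\dots=b_l=0\}\subset Y\cap\{s\neq0\}
$$
is a proper Poisson subvariety. Its equations are polynomial along the fibers, so its closure $\bar Z$ in $Y$ is analytic, and $\bar Z$ is again Poisson.

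By the Nullstellensatz, $C_s/\mathfrak p$ maps to a finite extension of $K$. Over a smaller ball, the minimal polynomial of a primitive element of this extension has a holomorphic root. After one more shrinking, this gives a holomorphic section of $Z$. Thus $\bar Z$ maps onto a ball, contrary to (b).
\end{proof}

\subsection{Proof of Theorem \ref{relative}}

We keep the notation of \S\,\ref{reduction}. It remains to show that $r=0$. Suppose $r>0$, and fix $t\in B$.

By Lemma \ref{borel}, all Hamiltonian vector fields on $Y$ are tangent to the fibers. So the compact K\"ahler manifold $Y_t$ carries a regular foliation of rank $2r$, whose determinant is trivialized by $v=\pi_M^r|_{Y_t}$. Let $\omega$ be a K\"ahler form on $M$. The $\db$-closed form $\iota_{\pi_M^r}\omega^{2r}$ is exact on $M_t$, because $H^{2r}(M_t,\CO_{M_t})=0$. Its restriction to $Y_t$ is $\iota_v(\omega|_{Y_t})^{2r}$, which is not exact by Proposition \ref{regular}. This contradiction completes the proof. \qed

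\section{Comparison of ranks under rational quotients}\label{sec-quotient}

To apply Theorem \ref{relative} to a rational quotient, we need to bound the rank on the base. The bound is required for singular Poisson subvarieties, where $\pi$ may acquire poles on a resolution. We therefore work on the smooth locus, and use the fact that Hamiltonian vector fields preserve the singular set.

\subsection{The rank on the base}

\begin{prop}\label{base-rank}
Let $Y\subset X$ be an irreducible Poisson subvariety. Let $f:Y\dashrightarrow R$ be a dominant meromorphic map to a compact complex manifold of dimension $m$ with $K_R$ pseudo-effective. Then, for local coordinates $z$ on $R$ and all $j>\tau$,
$$
\iota_{\pi^j}f^*(dz_1\wedge\dots\wedge dz_m)=0
$$
on the part of $Y_{\rm reg}$ where this form is defined.
\end{prop}

\begin{proof}
Let $d=\dim Y$. We may assume $2j\leq m$. For a $(b,0)$-form $\alpha$ on $Y_{\rm reg}$, defined locally up to a factor of modulus one, write
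$$
\|\alpha\|^2=\int_{Y_{\rm reg}}i^{b^2}\alpha\wedge\bar\alpha\wedge\omega^{d-b}.
$$
This is a constant multiple of the squared $L^2$-norm. We set $\|\alpha\|=0$ if $b>d$.

\emph{Step 1. A positive form.} Since $K_R$ is pseudo-effective, $R$ carries a measure which is locally of the form $\nu=e^\varphi i^{m^2}dz\wedge d\bar z$, with $\varphi$ plurisubharmonic. In particular $\nu$ has bounded density.

On $Y_{\rm reg}$ the map $f$ is holomorphic outside codimension two. The saturation of $f^*K_R$ in $\Omega^m_{Y_{\rm reg}}$ is reflexive of rank one, hence a line bundle. If $s$ is a local generator, then
$$
f^*\nu=e^\Phi i^{m^2}s\wedge\bar s .
$$
Here $\Phi=\varphi\circ f+\log|f^*dz/s|^2$ is plurisubharmonic, and it extends across the indeterminacy set. Put $\Omega=\iota_{\pi^j}s$, a holomorphic form of degree $a=m-2j$, and put $k=d-a$. The forms
$$
\Theta=i^{a^2}e^\Phi\,\Omega\wedge\bar\Omega,\qquad \theta=e^\Phi s\wedge\bar\Omega
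$$
do not depend on the choice of $s$. We must show that $\Omega=0$.

\emph{Step 2. Cut-off functions.} We have $\|e^{\Phi/2}s\|<\infty$, as one sees on a resolution of $Y$ on which $f$ is holomorphic. Lemma \ref{cutoff} provides compactly supported functions $0\leq\chi_N\leq1$ on $Y_{\rm reg}$, tending to $1$ pointwise, such that
$$
\sup|\pi^\sharp\partial\chi_N|\to0,\qquad \|e^{\Phi/2}\partial\chi_N\wedge s\|\to0 .
$$
Up to sign, the difference between $\partial\chi_N\wedge\iota_{\pi^j}s$ and $\iota_{\pi^j}(\partial\chi_N\wedge s)$ is the contraction of $s$ with $j\,\pi^\sharp(\partial\chi_N)\wedge\pi^{j-1}$. Since $\pi$ is bounded on $X$,
$$
|\partial\chi_N\wedge\Omega|\leq C\big(|\partial\chi_N\wedge s|+|\pi^\sharp\partial\chi_N|\,|s|\big).
$$
Consequently,
\begin{equation}\label{error}
\epsilon_N:=\|e^{\Phi/2}\partial\chi_N\wedge\Omega\|\longrightarrow0 .
\end{equation}

\emph{Step 3. The form $\theta$ is $\db$-closed.} The function $e^{\Phi/2}$ is plurisubharmonic and locally bounded, so it belongs to $W^{1,2}_{\rm loc}$. Set
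$$
\Psi=e^{\Phi/2}\partial\Omega+2\,\partial(e^{\Phi/2})\wedge\Omega,
$$
so that $\partial(e^\Phi\Omega)=e^{\Phi/2}\Psi$. A change of $s$ multiplies $\Psi$ by a function of modulus one. When $\Phi$ is smooth, direct differentiation gives
$$
i\partial\db\Theta=i^{(a+1)^2}\Psi\wedge\bar\Psi+i\partial\db\Phi\wedge\Theta .
$$
In general, apply this locally to smooth plurisubharmonic functions $\Phi_\delta$ decreasing to $\Phi$. The functions $e^{\Phi_\delta/2}$ are plurisubharmonic and locally uniformly bounded, so they converge weakly in $W^{1,2}_{\rm loc}$. Lower semicontinuity then gives the inequality of distributions
$$
i\partial\db\Theta\wedge\omega^{k-1}\geq i^{(a+1)^2}\Psi\wedge\bar\Psi\wedge\omega^{k-1}.
$$
Test it against $\chi_N^2$ and integrate by parts once. Since $\partial\Theta=i^{a^2}\Psi\wedge e^{\Phi/2}\bar\Omega$, we obtain
$$
\|\chi_N\Psi\|^2\leq2\Big|\int\chi_N\,\db\chi_N\wedge\partial\Theta\wedge\omega^{k-1}\Big|\leq2\,\epsilon_N\|\chi_N\Psi\| .
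$$
By \eqref{error} and Fatou's lemma, $\Psi=0$. Hence $\db\theta=\pm s\wedge\overline{\partial(e^\Phi\Omega)}=0$.

\emph{Step 4. Conclusion.} By Lemma \ref{contraction}, $\iota_{\pi^j}\omega^k=\db\gamma$ for a smooth form $\gamma$ on $X$. This identity restricts to $Y_{\rm reg}$, because $\pi$ is tangent to it. As $m+k=d+2j$, we can move the $2j$ contractions from one factor to the other, one at a time, and get
$$
s\wedge\iota_{\pi^j}\omega^k=\pm\,\Omega\wedge\omega^k\quad\text{on }Y_{\rm reg}.
$$
Therefore
$$
\int\chi_N\,\Theta\wedge\omega^k=\Big|\int\chi_N\,\theta\wedge\db\gamma\Big|
=\Big|\int\db\chi_N\wedge\theta\wedge\gamma\Big|\leq C\,\epsilon_N\|e^{\Phi/2}s\| .
$$
Letting $N\to\infty$ gives $\|e^{\Phi/2}\Omega\|=0$, and so $\Omega=0$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

\begin{lem}\label{meets}
Let $Y\subset X$ be an irreducible Poisson subvariety, and let $\mu:\tilde Y\to Y$ be a K\"ahler resolution which is an isomorphism over $Y_{\rm reg}$. Let $f:\tilde Y^0\to R^0$ be the submersion given by Theorem \ref{mrc}. Then the image under $\mu$ of every fiber of $f$ meets $\Sing Y\cup D_{2\tau}$.
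\end{lem}

\begin{proof}
Suppose that the image of the fiber over $t$ avoids $\Sing Y$. For a small ball $B\ni t$, the map $\mu$ identifies $M=f^{-1}(B)$ with an open subset of $Y_{\rm reg}$. Thus $M$ is a K\"ahler Poisson manifold.

The bracket of two functions pulled back from $B$ is constant on the compact connected fibers. So there is a Poisson structure $\pi_B$ for which $f:M\to B$ is a Poisson map. By Proposition \ref{base-rank},
$$
f^*\big(\iota_{\pi_B^{\tau+1}}dz\big)=\iota_{\pi^{\tau+1}}f^*dz=0,
$$
where $dz$ is a coordinate volume form on $B$. Hence $\pi_B$ has rank at most $2\tau$. The fibers are rationally connected, so Theorem \ref{relative} gives a point of $D_{2\tau}$ in the fiber over $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We prove the following statement by induction on dimension.
\begin{itemize}
\item[$(*)$] Every point of a Poisson subvariety $Y\subset X$ is joined to $Y\cap D_{2\tau}$ by a rational chain in $Y$.
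\end{itemize}
We may assume $Y$ irreducible. Put $Z=\Sing Y\cup(Y\cap D_{2\tau})$. By Lemma \ref{meets}, a general point of $Y$ is joined to $Z$ by a rational chain in $Y$. By Lemma \ref{specialize}, so is every point. The set $\Sing Y$ is empty or is a Poisson subvariety of smaller dimension. By induction, a chain ending on it can be continued to $D_{2\tau}$. This proves $(*)$.

In particular $D_{2\tau}$ is non-empty, so $\Dm=D_{2\tau}$ by \eqref{lower}. The theorem follows from $(*)$ and Lemma \ref{closure}.
\end{proof}

\subsection{Holomorphic forms and zero-cycles}

\begin{proof}[Proof of Corollary \ref{howard}]
Apply Lemma \ref{meets} with $Y=X$. Every fiber of $f:X^0\to R^0$ meets $\Dm$. By the proper mapping theorem, a single irreducible component $W$ meets all of them. This proves (i).

The fibers carry no holomorphic forms of positive degree. Filtering $\Omega^p_{X^0}$ by the powers of $f^*\Omega^1_{R^0}$, we see that every holomorphic $p$-form on $X^0$ is $f^*\eta$ for a form $\eta$ on $R^0$. The map $W_{\rm reg}\cap X^0\to R^0$ is generically submersive. So if $f^*\eta$ restricts to zero on $W_{\rm reg}$, then $\eta=0$. This proves (ii).

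Any two points of a connected curve with rational components are rationally equivalent. Thus (iii) follows from $(*)$.
\end{proof}

\section{Examples}\label{examples}

In this section $E$ denotes an elliptic curve with coordinate $z$.

\subsection{Vector fields}

Let $\xi$ be a holomorphic vector field with non-empty zero set $Z$ on a connected compact K\"ahler manifold $V$. The Poisson structure $\xi\wedge\partial_z$ on $V\times E$ has $\Dm=Z\times E$. Apply Corollary \ref{howard}(ii) to the forms $\eta\wedge dz$. It shows that no non-zero holomorphic form $\eta$ on $V$ restricts to zero on $Z_{\rm reg}$, which implies Howard's theorem.

For $V=\PP^1$ and $\xi=x\partial_x$ we have $\dim\Dm=\dim R=1$ and $h^{1,0}=1$. Products of copies of this surface show that the bounds in Corollary \ref{howard}(i) and (ii) are attained for every positive value of $\dim\Dm$.

\subsection{Transcendental leaves}

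On $\PP^2\times E$ take $\pi=(x\partial_x+\lambda y\partial_y)\wedge\partial_z$ with $\lambda\notin\mathbb Q$. A general leaf is the product of $E$ with a Zariski dense orbit in $\PP^2$. Every rational curve lies in a fiber $\PP^2\times\{z\}$, so no rational curve through a general point is tangent to the leaves. Thus the Zariski closure in Theorem \ref{main} cannot be replaced by a tangency condition.

\subsection{Poisson projective bundles}

Let $\rho:P\to Z$ be a projective bundle which is a Poisson map of connected manifolds. An example is the exceptional divisor of a Poisson blow-up as in \cite{CCYY25}. Theorem \ref{relative} applies over every ball in $Z$, whether or not $Z$ is K\"ahler. Hence every fiber of $\rho$ contains a point where the rank is at most the generic rank on $Z$. In particular, if the bracket of $Z$ is zero, then the zero set of the Poisson structure of $P$ maps onto $Z$.

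\subsection{A cubic fourfold}

Let $F(x_1,x_2,x_3)$ and $G(y_1,y_2,y_3)$ define smooth plane cubics, and consider on $\C^6$ the quadratic Poisson structure
$$
\hat\pi=\iota_{dF}(\partial_{x_1}\wedge\partial_{x_2}\wedge\partial_{x_3})
+\iota_{dG}(\partial_{y_1}\wedge\partial_{y_2}\wedge\partial_{y_3}).
$$
It descends to $\PP^5$. Since $F+G$ is a Casimir, it induces a Poisson structure $\pi$ on the smooth cubic fourfold $X=\{F+G=0\}$.

The zeros of $\pi$ are the points where $e\wedge\hat\pi=0$, with $e$ the Euler vector field. If $x\neq0$ and $y\neq0$, then $\hat\pi$ has rank four and $e\wedge\hat\pi\neq0$. If $y=0$, then $e\wedge\hat\pi=3F\,\partial_{x_1}\wedge\partial_{x_2}\wedge\partial_{x_3}$, and similarly if $x=0$. Hence $\Dm$ is the disjoint union of the two plane cubics.

On the other hand, $h^{3,1}(X)=1$. So the vanishing of $h^{p,q}$ for $|p-q|>\dim\Dm$ fails for Poisson structures. One may ask instead whether $h^{p,q}(X)=0$ for $q>\dim D_{2\tau+2p}$. Corollary \ref{howard}(ii) is the case $p=0$, and we do not prove the general case.

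\subsection{A Hopf surface}

The Poisson structure $xy\,\partial_x\wedge\partial_y$ descends to the quotient of $\C^2\setminus\{0\}$ by multiplication by $2$. It vanishes exactly on two elliptic curves. The surface contains no rational curve, since such a curve would lift to $\C^2\setminus\{0\}$. Hence Theorem \ref{main} fails without the K\"ahler hypothesis.

\appendix
\section{Cut-off functions adapted to the Poisson structure}\label{appendix}

We use the notation of Step 1 in the proof of Proposition \ref{base-rank}.

\begin{lem}\label{cutoff}
There are smooth compactly supported functions $0\leq\chi_N\leq1$ on $Y_{\rm reg}$, tending to $1$ pointwise, such that
$$
\sup|\pi^\sharp\partial\chi_N|=O(1/N),\qquad
\|e^{\Phi/2}\partial\chi_N\wedge s\|^2=O(1/N).
$$
\end{lem}

\begin{proof}
Put $S=\Sing Y$. If $S$ is empty, take $\chi_N=1$. Otherwise choose a finite open cover $\{U_\alpha\}$ of $X$, generators $g_{\alpha l}$ of $\mathcal I_S$ on $U_\alpha$, and a subordinate partition of unity $\rho_\alpha$. Set
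$$
h=\sum_{\alpha,l}\rho_\alpha|g_{\alpha l}|^2 .
$$
Locally, $h$ is comparable to the sum of the squared moduli of any system of generators of $\mathcal I_S$. Since $S$ is a Poisson subvariety of $X$, the vector fields $\pi^\sharp(dg_{\alpha l})$ have coefficients in $\mathcal I_S$. Hence
$$
|\pi^\sharp\partial h|\leq Ch .
$$
Choose a smooth function $\kappa:\mathbb R\to[0,1]$ equal to $0$ on $(-\infty,-2]$ and to $1$ on $[-1,\infty)$, and put $\chi_N=\kappa(N^{-1}\log h)$. These functions have compact support in $Y_{\rm reg}$, tend to $1$, and satisfy the first estimate.

For the second estimate we may assume $m<d$. Take a resolution $Y'\to Y$ on which $f$ is holomorphic and $\mathcal I_S$ generates the ideal of a divisor with normal crossing support. The pullbacks of $\nu$ and $\omega$ to $Y'$ have bounded coefficients. For a Hermitian metric on $Y'$ we therefore have
$$
\|e^{\Phi/2}\partial\chi_N\wedge s\|^2
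=\int_{Y'}f^*\nu\wedge i\partial\chi_N\wedge\db\chi_N\wedge\omega^{d-m-1}
\leq C\int_{Y'}|d\chi_N|^2\,dV .
$$
Cover $Y'$ by finitely many unit polydiscs, each relatively compact in a chart where $h$ is a positive smooth function times $\prod_{i\leq l}|w_i|^{2a_i}$, with $a_i\geq1$. In such a polydisc,
$$
|d\chi_N|^2\leq CN^{-2}\Big(1+\sum_{i\leq l}|w_i|^{-2}\Big),
$$
and $|w_i|\geq ce^{-N}$ for $i\leq l$ on the support of $d\chi_N$. The integral of $|w_i|^{-2}$ over this region is $O(N)$, which proves the lemma.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bea11} A. Beauville, {\it Holomorphic symplectic geometry: a problem list}, in Complex and Differential Geometry, Springer Proc. Math. 8 (2011), 49--63.

\bibitem{Bon93} A. Bondal, {\it Non-commutative deformations and Poisson brackets on projective spaces}, Max-Planck-Institut preprint 93-67 (1993).

\bibitem{BDPP13} S. Boucksom, J.-P. Demailly, M. P\u{a}un, and T. Peternell, {\it The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. 22 (2013), 201--248.

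\bibitem{Cam92} F. Campana, {\it Connexit\'e rationnelle des vari\'et\'es de Fano}, Ann. Sci. \'Ecole Norm. Sup. 25 (1992), 539--545.

\bibitem{Cam04} F. Campana, {\it Orbifolds, special varieties and classification theory}, and {\it An appendix}, Ann. Inst. Fourier 54 (2004), 499--630 and 631--665.

\bibitem{CL73} J. Carrell and D. Lieberman, {\it Holomorphic vector fields and Kaehler manifolds}, Invent. Math. 21 (1973), 303--309.

\bibitem{CCYY25} X. Chen, Y. Chen, S. Yang, and X. Yang, {\it Holomorphic Koszul--Brylinski homologies of Poisson blow-ups}, Acta Math. Sin. (Engl. Ser.) 41 (2025), 1462--1490.

\bibitem{CY80} S.-Y. Cheng and S.-T. Yau, {\it On the existence of a complete K\"ahler metric on non-compact complex manifolds and the regularity of Fefferman's equation}, Comm. Pure Appl. Math. 33 (1980), 507--544.

\bibitem{Dem02} J.-P. Demailly, {\it On the Frobenius integrability of certain holomorphic $p$-forms}, in Complex Geometry (G\"ottingen, 2000), Springer (2002), 93--98.

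\bibitem{DPS93} J.-P. Demailly, T. Peternell, and M. Schneider, {\it K\"ahler manifolds with numerically effective Ricci class}, Compositio Math. 89 (1993), 217--240.

\bibitem{DPPT22} S. Druel, J. V. Pereira, B. Pym, and F. Touzet, {\it A global Weinstein splitting theorem for holomorphic Poisson manifolds}, Geom. Topol. 26 (2022), 2831--2853.

\bibitem{DPPT26} S. Druel, J. V. Pereira, B. Pym, and F. Touzet, {\it Bondal's conjecture in dimension five}, arXiv:2606.03424.

\bibitem{Fuj78} A. Fujiki, {\it Closedness of the Douady spaces of compact K\"ahler spaces}, Publ. Res. Inst. Math. Sci. 14 (1978), 1--52.

\bibitem{GHS03} T. Graber, J. Harris, and J. Starr, {\it Families of rationally connected varieties}, J. Amer. Math. Soc. 16 (2003), 57--67.

\bibitem{GP13} M. Gualtieri and B. Pym, {\it Poisson modules and degeneracy loci}, Proc. Lond. Math. Soc. 107 (2013), 627--654.

\bibitem{How72} A. Howard, {\it Holomorphic vector fields on algebraic manifolds}, Amer. J. Math. 94 (1972), 1282--1290.

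\bibitem{KMM92} J. Koll\'ar, Y. Miyaoka, and S. Mori, {\it Rationally connected varieties}, J. Algebraic Geom. 1 (1992), 429--448.

\bibitem{Lie78} D. Lieberman, {\it Compactness of the Chow scheme: applications to automorphisms and deformations of K\"ahler manifolds}, in Lecture Notes in Math. 670, Springer (1978), 140--186.

\bibitem{LPT18} F. Loray, J. V. Pereira, and F. Touzet, {\it Singular foliations with trivial canonical class}, Invent. Math. 213 (2018), 1327--1380.

\bibitem{Ou25} W. Ou, {\it A characterization of uniruled compact K\"ahler manifolds}, arXiv:2501.18088.

\bibitem{Pol97} A. Polishchuk, {\it Algebraic geometry of Poisson brackets}, J. Math. Sci. (New York) 84 (1997), 1413--1444.

\bibitem{Som73} A. Sommese, {\it Borel's fixed point theorem for Kaehler manifolds and an application}, Proc. Amer. Math. Soc. 41 (1973), 51--54.

\end{thebibliography}
\end{document}
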